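\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tU}{\widetilde U}
\newcommand{\st}{s{\operatorname{-}}t}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{A nearly optimal quantum algorithm for $\st$ minimum cut and maximum flow on dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
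The minimum $\st$ cut problem asks for the lightest set of edges separating two given vertices, and its dual asks for a maximum flow between them. We give a quantum algorithm that solves both problems exactly. On an undirected graph with $n$ vertices and integral edge weights at most $W$ it uses $\tO(n^{3/2}\sqrt W)$ queries \emph{and time}, with either adjacency list or adjacency matrix access. We prove that this is optimal up to polylogarithmic factors for every $1\le W\le n$. A second algorithm attains the same query bound on directed graphs given by their adjacency matrix. On dense graphs the best previous query bounds were $\tO(n^{11/6}W^{1/3})$ for a weighted undirected minimum cut and $O(n^{11/6})$ for an unweighted maximum flow. The exponent $3/2$ was known for the cut in an unweighted undirected graph, through an algorithm that can take exponential time.
\end{abstract}

\section{Introduction}
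Consider a graph $G$ with $n$ vertices, $m$ edges and integral edge weights at most $W$, together with a source $s$ and a sink $t$. Ford and Fulkerson \cite{FF56} showed that the largest value of a flow from $s$ to $t$ equals the smallest weight $\lambda=\lambda_{st}(G)$ of a cut separating them. When $W$ is polynomially bounded, as we assume throughout, a maximum flow and a minimum cut can be found classically in time $\tO(m+n^{3/2})$ \cite{BLLSSSW21} or $m^{1+o(1)}$ \cite{CKLPGS22}. Little room is left for classical algorithms, since they need $\Omega(m)$ queries to the graph \cite{AAL21}.

Quantum algorithms for flows were first studied by Ambainis and \v{S}palek \cite{AS06}. Lin and Lin \cite{LL16} showed that a maximum flow in a unit capacity graph can be found with $O(n^{11/6})$ queries to the adjacency matrix, and Senge \cite{Sen26} reports the refinement $\tO(n^{3/2}\sqrt{\min\{\lambda,n^{2/3}\}+1})$. For weighted undirected graphs, Apers, Auza and Lee \cite{AAL21} compute a minimum $\st$ cut with $\tO(\sqrt m\,n^{5/6}W^{1/3})$ adjacency list queries or $\tO(n^{11/6}W^{1/3})$ adjacency matrix queries. Their algorithm does not produce a flow and is not time efficient, and they leave both points open.

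The closest earlier result is due to Lu, Ren and Liu \cite{LRL26}. As a special case of a theorem on multicuts, they show that a minimum $\st$ cut of a simple graph\footnote{By a simple graph we mean an undirected graph in which every edge has weight $1$.} can be found with $\tO(n+\min\{m,n^{3/2}\})$ adjacency list queries, and that $\Omega(n^{3/2})$ queries are needed on dense instances. Their algorithm may enumerate exponentially many cuts. It does not treat weights or directions, and it does not output a flow.

In this paper we give a quantum algorithm that finds a minimum $\st$ cut \emph{and} a maximum $\st$ flow of a weighted undirected graph with $\tO(\sqrt{mn}+n\sqrt\lambda)$ adjacency list queries, in time $\tO(n^{3/2}+n\sqrt\lambda)$ (Theorem~\ref{thm:main}). With adjacency matrix access the latter expression bounds both queries and time (Corollary~\ref{cor:matrix}). Since $\lambda<nW$, all of these bounds are
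\[
\tO(n^{3/2}\sqrt W)\enspace .
\]
This settles both points left open in \cite{AAL21}. To our knowledge, no earlier algorithm for either exact problem runs in time $o(m)$ on dense simple graphs. We also show that $\tO(n^{3/2}+n\sqrt\lambda)$ adjacency matrix queries suffice for both problems on \emph{directed} graphs (Theorem~\ref{thm:directed}), which lowers the exponent of Lin and Lin from $11/6$ to $3/2$.

The dependence on both $n$ and $W$ is optimal up to polylogarithmic factors. For $W\le n$, computing $\lambda$ alone takes $\Omega(n^{3/2}\sqrt W)$ queries in either model (Theorem~\ref{thm:lower_value}). Finding a maximum flow of a simple graph takes $\Omega(\min\{m,n^{3/2}\})$ adjacency list queries (Theorem~\ref{thm:lower_flow}), so the query complexity of that problem is now determined at every density. We do not determine the complexity of the cut alone on sparse graphs, and for directed graphs we make no claim about running time.

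Both algorithms grow an explicitly known subgraph $H$ of $G$ until it carries a maximum flow. Jiang, Nanongkai and Sawettamalya \cite{JNS26} take such an approach in the cut query model of \cite{RSW18}, where $\tO(n\sqrt\lambda+n)$ queries are now known to suffice for a flow (see \cite{BG26} and the work of Jiang and Terao discussed there). It is not enough for us that $H$ be small. A maximum flow in a simple graph can need $n^{3/2}$ edges, and Grover search for that many edges among $n^2$ positions costs $n^{7/4}$. We must also know where to look.

This information comes from \emph{potentials}, which place the vertices in an interval of length somewhat larger than $n$, with $s$ and $t$ at its ends. Around most points of the interval the vertices are sparse at every scale. We call a pair of vertices \emph{long} if its length exceeds the scales at which its endpoints are crowded. Most threshold cuts are then crossed by long pairs only, and there are just $O(nr)$ long pairs of length about $r$. The potentials we use have $\tO(n\lambda/r)$ relevant edges of that length. The scale $r$ cancels in the cost of Grover search, leaving $\tO(n\sqrt\lambda)$. Related trade-offs between the length of edges and their number underlie the layering argument of Even and Tarjan \cite{ET75} and the weighted push-relabel algorithm of \cite{BBST24}. In the adjacency list model we group vertices by degree, as is also done in \cite{LRL26}.

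It remains to choose potentials whose long edges make progress. For undirected graphs we minimize the total length of the known edges plus a convex regularizer, in the spirit of mirror descent \cite{NY83}. The regularizer lives on a sparsifier of the unknown edges, obtained with the algorithm of Apers and de Wolf \cite{AdW22}. (Sparsifying only the unknown part of the graph is an idea also used in \cite{JNS26}.) One can think of the regularizer as borrowed capacity. We halve it repeatedly, and we show that after each halving a polylogarithmic number of batches of long edges makes up for the loss. Each potential is the dual of a minimum cost flow in a known graph with few edges, which makes the algorithm time efficient.

Directed graphs have no such sparsifiers. There we add one arc at a time, and use the mean of a Gibbs distribution on potentials. This builds on the center of gravity method that Blikstad et al.\ \cite{BBEMN22} use for bipartite matching and on the exponential weights on cuts in \cite{JNS26}. We arrange that the cost of finding an arc is proportional to the progress it brings. A different accounting of this kind is used for general matching in \cite{LRLT26}.

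\section{Preliminaries}
\subsection{Graph notation and background}
Except in Section~\ref{sec:directed}, the input $G$ is undirected. A graph $K$ on the vertex set $V$ is given by a nonnegative weight $w_K(e)$ for each pair $e$ of vertices, and its edges are the pairs of positive weight. We add, subtract and scale graphs by doing so to their weights. The input has weights in $\{0,\dots,W\}$, where $W\le n^{O(1)}$, and to shorten bounds we assume $m\ge n\ge3$. A \emph{subgraph} of $G$ keeps the original weights of its edges. We write $d(v)$ for the number of neighbors of $v$ in $G$, and $x_+$ for $\max\{x,0\}$. The notation $\tO$ hides factors polylogarithmic in $n$.

For $X\subseteq V$, let $K(X)$ be the total weight of the edges of $K$ between $X$ and $V\setminus X$. We write $K\preceq K'$ if $K(X)\le K'(X)$ for all $X$. A \emph{shore} is a set that contains $s$ but not $t$, and $\lambda_{st}(K)$ is the minimum of $K(X)$ over shores. We abbreviate $\lambda_{st}(G)$ to $\lambda$. For $y\in\R^V$ put $X_\theta=\{v:y_v\le\theta\}$ and
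\begin{equation}\label{eq:coarea}
\|y\|_K=\sum_{\{u,v\}}w_K(\{u,v\})\,|y_u-y_v|=\int_{\R}K(X_\theta)\,d\theta\enspace .
\end{equation}
This is a seminorm, and $K\preceq K'$ implies $\|y\|_K\le\|y\|_{K'}$ for every $y$.

A \emph{potential of height $B$} is a vector $y\in[0,B]^V$ with $y_s=0$ and $y_t=B$. The \emph{length} of a pair $\{u,v\}$ is $|y_u-y_v|$. For a potential, $X_\theta$ is a shore whenever $\theta\in[0,B)$, so $\|y\|_K\ge B\lambda_{st}(K)$. We optimize over potentials with the following classical result.

\begin{theorem}[\cite{BLLSSSW21}]\label{thm:mcf}
In a directed graph with $N$ vertices, $M$ arcs, and integral capacities and costs of absolute value $N^{O(1)}$, a maximum flow and a minimum cost circulation can be computed with high probability in time $\tO(M+N^{3/2})$.
\end{theorem}

\begin{corollary}\label{cor:dual}
Suppose that each arc $a=(u,v)$ of a directed graph with $N$ vertices and $M$ arcs carries nonnegative integers $c_a,b_a\le N^{O(1)}$, and let $B\le N^{O(1)}$ be a positive integer. A potential of height $B$ minimizing $\sum_{a=(u,v)}c_a(y_v-y_u-b_a)_+$ can be found with high probability in time $\tO(M+N^{3/2})$.
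\end{corollary}

\begin{proof}
Give arc $a$ capacity $c_a$ and cost $b_a$, and add an arc $(t,s)$ of cost $-B$ whose capacity is too large to be saturated. The linear programming dual of this circulation problem is to minimize the stated sum subject to $y_t-y_s\ge B$. An optimal dual solution is given by the distances in the residual graph of an optimal circulation, measured from a new vertex with zero cost arcs to all others. These distances can be computed in time $\tO(M+N)$ \cite{BNW22}. Translating so that $y_s=0$ and then truncating to $[0,B]$ increases no term of the sum.
\end{proof}

\subsection{Quantum models and background}
An adjacency matrix query returns the weight of a given pair. An adjacency list query returns the degree of a given vertex, or its $i$th neighbor and the weight of that edge, where the lists are in arbitrary order. Queries may be made in superposition. As in \cite{AdW22,AL21}, time counts queries, elementary gates, and operations on a quantum-read classical-write random access memory. We may assume that $W$ is known, since quantum maximum finding \cite{DH96} determines it in time $\tO(n)$.

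We use three standard forms of Grover search.

\begin{theorem}[see \cite{BBHT98,DHHM06,LL16}]\label{thm:search}
Given oracle access to $x\in\{0,1\}^N$ with $N\le n^{O(1)}$, each of the following can be done with error probability $n^{-c}$, for any constant $c$.
\begin{enumerate}[label=(\alph*)]
\item Find all ones of $x$, with $\tO(\sqrt{N(|x|+1)})$ queries and time.
\item Given $0<k\le N$, make $\tO(\sqrt{N/k})$ queries and return either a one of $x$ or nothing, where a one is returned if $|x|\ge k$.
\item Find the position $j$ of the first one of $x$ with $\tO(\sqrt j)$ queries, or report after $\tO(\sqrt N)$ queries that there is none.
\end{enumerate}
\end{theorem}

Our main algorithm assigns a random number to every pair of vertices. It has no time to write these numbers down, but bounded independence makes this unnecessary.

\begin{lemma}[{\cite[Section 3]{AdW22}}]\label{lem:random}
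A quantum algorithm that runs in time $q$ with oracle access to a uniformly random string of length $n^{O(1)}$ can be simulated without this oracle in time $\tO(q)$, with the same number of queries to its input.
\end{lemma}

Until the last step in the proof of Theorem~\ref{thm:main} we assume access to such a string.

\subsection{Sparsifiers and thinned graphs}
Let $\res_K(e)$ be the effective resistance in $K$ between the endpoints of an edge $e$. Recall that $\sum_e w_K(e)\res_K(e)\le n-1$.

\begin{theorem}[\cite{SS11,Tro12}]\label{thm:sampling}
There is a constant $C$ with the following property. Keep each edge $e$ of $K$ independently with probability $p_e\ge\min\{1,Cw_K(e)\res_K(e)\log n\}$, and give it weight $w_K(e)/p_e$. With high probability the resulting graph $K'$ satisfies $\frac12K\preceq K'\preceq\frac32K$.
\end{theorem}

The next result comes from applying the data structure of \cite{SS11} to the output of the quantum spectral sparsification algorithm.

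\begin{theorem}[\cite{AdW22}]\label{thm:resistance}
Let $K$ be a weighted graph with $n$ vertices and $m$ edges. A quantum algorithm can with high probability build a classical data structure that approximates $\res_K(e)$ to within a constant factor, for any given edge $e$, in time $\tO(1)$. The construction takes time $\tO(\sqrt{mn})$ with adjacency list access and $\tO(n^{3/2})$ with adjacency matrix access.
\end{theorem}

A sparsifier increases edge weights, so its flows need not be feasible in the original graph. We therefore also use graphs that approximate a $\delta$ fraction of every cut without increasing any weight. Let $L=\lceil\log_2(nW)\rceil$.

\begin{lemma}[thinning]\label{lem:thin}
Let $H$ be an explicitly known subgraph of $G$ and let $U=G-H$. Within the time bounds of Theorem~\ref{thm:resistance} we can compute a graph $\tU$, and implicitly define graphs $U_\delta$ for $\delta\in\{1,\frac12,\dots,2^{-L}\}$, such that the following hold with high probability.
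\begin{enumerate}[label=(\roman*)]
\item $\tU$ has $\tO(n)$ edges and integral weights, and $\frac12U\preceq\tU\preceq\frac32U$.
\item $\frac12\delta U\preceq U_\delta\preceq\frac32\delta U$. Each $w_{U_\delta}(e)$ is a multiple of $2^{-L}$ and is at most $w_U(e)$. Moreover, $U_{2^{-L}}=2^{-L}\tU$.
\item $U_\delta=P_\delta+R_\delta$, where $P_\delta$ is an explicit graph with $\tO(n)$ edges and $R_\delta$ is a subgraph of $G$. Whether a given edge of $G$ lies in $R_\delta$ can be decided in time $\tO(1)$, and each vertex $v$ has $O(\delta d(v)+\log n)$ neighbors in $R_\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U^+$ be $G$ with the weight of every edge of $H$ lowered to $n^{-2}$. A query to $U^+$ costs $O(1)$ queries to $G$ and a lookup in $H$. The effective conductance between the endpoints of an edge of $U$ is at least $1$ in $U$. In $U^+$ it is larger by at most the total added weight, which is at most $1$. Thus Theorem~\ref{thm:resistance}, applied to $U^+$, gives estimates $\widehat{\res}(e)$ with $\res_U(e)\le\widehat{\res}(e)\le O(\res_U(e))$ for all edges $e$ of $U$.

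Let $q_e$ be the least element of $\{1,\frac12,\dots,2^{-L}\}$ that is at least $\min\{1,Cw_U(e)\widehat{\res}(e)\log n\}$. Then $\sum_eq_e\le O(n\log n)+m2^{-L}=O(n\log n)$. Let the $\xi_e$ be fresh independent random variables, uniform on the multiples of $2^{-L}$ in $(0,1]$. An edge $e$ of $U$ belongs to $U_\delta$ if $\xi_e\le\max\{\delta,q_e\}$, in which case it has weight $\delta w_U(e)/\max\{\delta,q_e\}$. Put $\tU=2^LU_{2^{-L}}$.

The edges of $\tU$ are those with $\xi_e\le q_e$. By a Chernoff bound there are $O(n\log n)$ of them, so Theorem~\ref{thm:search}(a) finds them in the stated time. Theorem~\ref{thm:sampling}, applied to each $U_\delta/\delta$, now gives (i) and (ii). Let $P_\delta$ be the restriction of $U_\delta$ to the edges of $\tU$. Every other edge of $U_\delta$ has $q_e<\xi_e\le\delta$ and so keeps its original weight. Another Chernoff bound gives the degree bound in (iii).
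\end{proof}

In particular, $\tU$ has total weight at most $n^2W$, and
\begin{equation}\label{eq:sandwich}
\tfrac13\delta\tU\preceq U_\delta\preceq3\delta\tU\enspace .
\end{equation}

\subsection{Long pairs}
\begin{definition}[radius, long pair]
Fix a potential $y$, and let $N_v(r)$ be the number of vertices $u$ with $|y_u-y_v|\le r$. The \emph{radius} $\rho_v$ of $v$ is the largest $r\in\{1,2,4,\dots\}$ with $N_v(r)\ge r$. A pair $\{u,v\}$ is \emph{long} for $y$ if $|y_u-y_v|>4\max\{\rho_u,\rho_v\}$. We let $Q_r$ be the set of ordered pairs $(u,v)$ with $\rho_u\le r$ and $|y_u-y_v|\le r$.
\end{definition}

\begin{lemma}\label{lem:long}
Every potential $y$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $|Q_r|\le2nr$, and $Q_r$ contains both orderings of every long pair of length at most $r$.
\item There is a set $Z\subseteq\R$ of measure at most $12n$ such that, for $\theta\notin Z$, every pair separated by $X_\theta$ is long.
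\item $\sum_{v:\,d(v)>4\rho_v}d(v)^2\le16\|y\|_G$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $r\ge\rho_v$ and $r'$ is the power of two in $(r,2r]$, then $N_v(r)\le N_v(r')<r'$. Hence
\begin{equation}\label{eq:sparse}
N_v(r)<2r\qquad\text{for all real }r\ge\rho_v\enspace .
\end{equation}
This bounds $|Q_r|$, and the rest of (a) is immediate from the definitions.

For (b), let $Z=\bigcup_v[y_v-4\rho_v,y_v+4\rho_v]$. If a pair is not long, then the interval between its two potentials lies in $Z$. To bound the measure of $Z$, go through the intervals $I_v=[y_v-\rho_v,y_v+\rho_v]$ in order of decreasing radius, and select each one that is disjoint from those already selected. A selected interval $I_x$ contains the potentials of at least $\rho_x$ vertices, so the selected radii sum to at most $n$. Every $I_v$ meets a selected $I_x$ with $\rho_x\ge\rho_v$. Thus $Z$ is covered by the intervals $[y_x-6\rho_x,y_x+6\rho_x]$ for selected $x$, which have total length at most $12n$.

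For (c), suppose that $d(v)>4\rho_v$. By \eqref{eq:sparse} with $r=d(v)/4$, more than $d(v)/2$ edges at $v$ have length greater than $d(v)/4$. Their weights are at least $1$, so they contribute at least $d(v)^2/8$ to $\|y\|_G$. Summing over $v$ counts each edge at most twice.
\end{proof}

\section{Main algorithm}\label{sec:main}
In this section all potentials have height $B$, and the parameters are
\[
\eta=\frac1{2L},\qquad B=\frac{24n}{\eta}=48nL,\qquad\alpha=\frac{n}{32B},\qquad\beta=\frac1{16nW}\enspace .
\]
Let $b_0=0$ and $b_{j+1}=b_j+\beta(1+\lfloor\alpha b_j/\beta\rfloor)$, so that $(1+\alpha)b_j\le b_{j+1}\le(1+\alpha)b_j+\beta$. Let $\Bcal$ be the set of those $b_j$ that are at most $B$. It consists of $J=O(L^2)$ multiples of $\beta$, and every $x\in[0,B]$ is within $\alpha x+\beta$ of one of them. The regularizer is built from the convex function
\[
\psi(z)=\frac{|z|}4+\frac1{4J}\sum_{b\in\Bcal}(|z|-b)_+\enspace ,\qquad\text{which satisfies}\qquad\frac{|z|}4\le\psi(z)\le\frac{|z|}2\enspace .
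\]

The algorithm works in \emph{phases}. During a phase the known subgraph $H$ and the graph $\tU$ are fixed, and newly found edges are collected in a graph $A$. For each value of $\delta$ we minimize over potentials the function
\begin{equation}\label{eq:Psi}
\Psi_{A,\delta}(y)=\bigl(\|y\|_H-B\lambda_{st}(H)\bigr)+\|y\|_A+\delta\sum_{\{u,v\}}w_{\tU}(\{u,v\})\,\psi(y_u-y_v)\enspace .
\end{equation}
All three terms are convex and nonnegative, and the last is at least $\frac\delta4\|y\|_{\tU}$.

\begin{algorithm}[H]
\caption{Maximum $\st$ flow and minimum $\st$ cut in an undirected graph}
\label{alg:main}
\hspace*{\algorithmicindent}\textbf{Input:} Oracle access to $G$, and the vertices $s,t$.\\
\hspace*{\algorithmicindent}\textbf{Output:} A maximum $\st$ flow of $G$ and the shore of a minimum $\st$ cut.
\begin{algorithmic}[1]
\State Let $H$ be the empty graph.
\Loop
  \State Apply Lemma~\ref{lem:thin} to $U=G-H$, obtaining $\tU$ and the graphs $U_\delta$.\label{line:thin}
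  \State Set $\gamma\gets\lambda_{st}(H+\tU)-\lambda_{st}(H)$, and let $A$ be the empty graph.\label{line:gap}
  \State If $\gamma=0$, return a maximum flow of $H$ and a minimum shore of $H+\tU$.\label{line:return}
  \For{$\delta=1,\frac12,\dots,2^{1-L}$}
    \While{a minimizer $y$ of $\Psi_{A,\delta}$ has $\Psi_{A,\delta}(y)<(1-\eta)B\gamma$}\label{line:min}
      \State Set $A\gets A+A'$, where $A'$ is $U_\delta$ restricted to the pairs that are long for $y$.\label{line:learn}
    \EndWhile
    \State Set $\gamma\gets(1-\eta)\gamma$.
  \EndFor
  \State Add all edges of $A$ and $\tU$ to $H$, with their weights in $G$.\label{line:add}
\EndLoop
\end{algorithmic}
\end{algorithm}

We call an execution of Line~\ref{line:learn} a \emph{round}. An edge may be added to $A$ in several rounds, and its weights then accumulate. We first show that the algorithm is correct and has few rounds, and afterwards consider the cost of a round.

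\begin{theorem}\label{thm:correct}
Suppose that no subroutine of Algorithm~\ref{alg:main} fails. Then it returns a maximum $\st$ flow and a minimum $\st$ cut of $G$ after $O(L^5)$ phases, each of which has $O(L^4)$ rounds.
\end{theorem}

The proof rests on two claims. The first quantifies the convexity of $\psi$.

\begin{claim}\label{clm:convex}
For all $z,z'\in[-B,B]$,
\[
\psi(z)+\psi(z')-2\psi\Bigl(\frac{z+z'}2\Bigr)\ge\frac{|z-z'|-\alpha(|z|+|z'|)-2\beta}{8J}\enspace .
\]
\end{claim}

\begin{proof}
As $\psi$ is even, we may assume that $x=(z+z')/2$ is nonnegative. Choose $b\in\Bcal$ with $|x-b|\le\alpha x+\beta$, and let $h(\cdot)=(\cdot-b)_+$. The function $\psi-h/(4J)$ is convex, so the left-hand side is at least
\[
\frac{h(z)+h(z')-2h(x)}{4J}=\frac{\bigl(|z-z'|/2-|x-b|\bigr)_+}{4J}\enspace .
\]
The claim follows because $2x\le|z|+|z'|$.
\end{proof}

The second claim says that every round makes progress. The new edges raise the objective near the old minimizer, and by Claim~\ref{clm:convex} the objective was already large far from it. For a shore $X$ write $f(X)=H(X)-\lambda_{st}(H)\ge0$.

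\begin{claim}\label{clm:progress}
Let $\gamma\ge\frac12$ and suppose that
\begin{equation}\label{eq:invariant}
f(X)+A(X)+\delta\tU(X)\ge\gamma\qquad\text{for every shore }X\enspace .
\end{equation}
Let $y$ be a minimizer of $\Psi_{A,\delta}$ with $\Psi_{A,\delta}(y)<(1-\eta)B\gamma$, and let $A'$ be as in Line~\ref{line:learn}. Then
\[
\min\Psi_{A+A',\delta}\ge\min\Psi_{A,\delta}+\frac{n\gamma}{16J}\enspace .
\]
\end{claim}

\begin{proof}
Write $\Psi=\Psi_{A,\delta}$. We first show that $\|y\|_{A'}$ is large. For $\theta\in[0,B)$ let $g(\theta)=f(X_\theta)+A(X_\theta)\ge0$. By \eqref{eq:coarea}, the integral of $g$ is the sum of the first two terms of $\Psi(y)$, so it is less than $(1-\eta)B\gamma$. Let $Z$ be the set from Lemma~\ref{lem:long}(b). For $\theta\in[0,B)\setminus Z$, equations \eqref{eq:sandwich} and \eqref{eq:invariant} give
\[
A'(X_\theta)=U_\delta(X_\theta)\ge\tfrac13\delta\tU(X_\theta)\ge\tfrac13(\gamma-g(\theta))\enspace .
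\]
Integrating over these $\theta$ and using $\eta B=24n$, we obtain
\begin{equation}\label{eq:mass}
\|y\|_{A'}\ge\tfrac13\bigl((B-12n)\gamma-(1-\eta)B\gamma\bigr)=4n\gamma\enspace .
\end{equation}

Now let $y'$ minimize $\Psi_{A+A',\delta}$. The increase of the minimum is
\begin{equation}\label{eq:increase}
\bigl(\Psi(y')-\Psi(y)\bigr)+\|y'\|_{A'}\enspace ,
\end{equation}
and both summands are nonnegative. If $\Psi(y')\ge B\gamma$, then the first is at least $24n\gamma$ and we are done. We may therefore assume that $\Psi(y)$ and $\Psi(y')$ are both below $B\gamma$, so that $\delta\|y\|_{\tU}$ and $\delta\|y'\|_{\tU}$ are at most $4B\gamma$.

Let $D=\delta\|y-y'\|_{\tU}$, and suppose first that $D\le n\gamma$. Since $A'\preceq U_\delta\preceq3\delta\tU$, the triangle inequality and \eqref{eq:mass} give $\|y'\|_{A'}\ge4n\gamma-3D\ge n\gamma$, which suffices.

Suppose instead that $D>n\gamma$. The midpoint $(y+y')/2$ is a potential, so its value under $\Psi$ is at least $\Psi(y)$. We use the convexity of the first two terms of \eqref{eq:Psi} and apply Claim~\ref{clm:convex} to each edge of $\tU$. This gives
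\[
\Psi(y')-\Psi(y)\ge\Psi(y')+\Psi(y)-2\Psi\Bigl(\frac{y+y'}2\Bigr)\ge\frac{D-8\alpha B\gamma-2\beta n^2W}{8J}\enspace .
\]
Here $8\alpha B\gamma=n\gamma/4$ and $2\beta n^2W=n/8\le n\gamma/4$. Hence \eqref{eq:increase} is at least $n\gamma/(16J)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:correct}]
Consider one phase. Let $\nu=\lambda-\lambda_{st}(H)$, and let $\gamma_0$ be the integer computed in Line~\ref{line:gap}. These are the minima over shores of $f(X)+U(X)$ and of $f(X)+\tU(X)$, respectively. As $f\ge0$, Lemma~\ref{lem:thin}(i) gives
\begin{equation}\label{eq:gamma}
\nu/2\le\gamma_0\le3\nu/2\enspace .
\end{equation}

If $\gamma_0=0$, then the returned shore $X$ has $f(X)=\tU(X)=0$. Hence $U(X)=0$ and $G(X)=\lambda_{st}(H)$. The returned flow is feasible in $G$ and has value $G(X)$, so both outputs are optimal.

Otherwise $\gamma_0\ge1$, and throughout the phase $\gamma\ge(1-\eta)^L\gamma_0\ge\gamma_0/2\ge\frac12$. We check that \eqref{eq:invariant} is an invariant. It holds initially by the definition of $\gamma_0$, and enlarging $A$ preserves it. When the while loop ends, every potential has $\Psi_{A,\delta}\ge(1-\eta)B\gamma$. Take the potential that is $0$ on a shore $X$ and $B$ elsewhere. Since $\psi(z)\le|z|/2$, we get
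\[
f(X)+A(X)+\tfrac\delta2\tU(X)\ge(1-\eta)\gamma\enspace ,
\]
which is \eqref{eq:invariant} for the next values of $\delta$ and $\gamma$. Thus Claim~\ref{clm:progress} applies to every round. Before any round the minimum of $\Psi_{A,\delta}$ lies in $[0,B\gamma)$, so there are at most $16JB/n=768JL$ rounds for each $\delta$.

At the end of the phase, the graph $A^*=A+2^{-L}\tU$ satisfies $f(X)+A^*(X)\ge\gamma_0/2\ge\nu/4$ for every shore $X$. By Lemma~\ref{lem:thin}(ii), $A^*$ is a sum of at most $\kappa=768JL^2+1=O(L^4)$ graphs, none of which gives an edge more weight than $U$ does. The graph $H'$ produced in Line~\ref{line:add} therefore satisfies
\[
H'(X)-\lambda_{st}(H)\ge f(X)+\frac{A^*(X)}\kappa\ge\frac{f(X)+A^*(X)}\kappa\ge\frac\nu{4\kappa}
\]
for every shore $X$. So each phase multiplies $\nu$ by at most $1-1/(4\kappa)$. As $\nu$ is an integer that starts below $nW$, it is zero after $O(\kappa L)$ phases. The algorithm then stops by \eqref{eq:gamma}.
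\end{proof}

\subsection{Implementation by a quantum algorithm}
The main task is to find the long edges in Line~\ref{line:learn}. The graph $P_\delta$ is explicit, so only $R_\delta$ needs to be searched.

\begin{claim}\label{clm:find}
Let $y$ be a potential with $\|y\|_{R_\delta}\le\Lambda$ and $\delta\|y\|_G\le\Lambda$. Then $R_\delta$ has $\tO(\sqrt{n\Lambda})$ long edges. With high probability they can all be found, without knowing $\Lambda$, in time $\tO(\sqrt{n\Lambda}+n)$ with adjacency matrix access and in time $\tO(\sqrt{n\Lambda}+\sqrt{mn})$ with adjacency list access.
\end{claim}

\begin{proof}
Sort the vertices by potential and compute all radii by binary search, in time $\tO(n)$. The edges of $R_\delta$ have weight at least $1$, so at most $2\Lambda/r$ of them have length greater than $r/2$. By Lemma~\ref{lem:long}(a), at most $\min\{2nr,2\Lambda/r\}\le2\sqrt{n\Lambda}$ long edges have length in $(r/2,r]$. Summing over the powers of two $r$ between $1$ and $2B$ gives the first assertion.

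With matrix access, for each such $r$ we search $Q_r$ for the long edges of $R_\delta$ with length in $(r/2,r]$. The partners of a vertex in $Q_r$ are consecutive in the sorted order, so prefix sums let us index $Q_r$ in time $\tO(1)$. There are at most $\min\{2nr,n^2\}$ positions, and at most $4\Lambda/r$ are marked. By Theorem~\ref{thm:search}(a) the search takes time $\tO(\sqrt{n\Lambda}+n)$.

With list access, we read all degrees and distinguish two kinds of vertices. First consider those with $d(v)\le4\rho_v$. For each power of two $r$ between $1$ and $2n$, concatenate the lists of such vertices with $d(v)\in(r/2,r]$. This gives at most $nr$ entries. A long edge among them has length greater than $4\rho_v\ge d(v)>r/2$, so at most $4\Lambda/r$ entries are long edges of $R_\delta$. Finding them again takes time $\tO(\sqrt{n\Lambda}+n)$.

For each vertex in $S=\{v:d(v)>4\rho_v\}$ we instead find \emph{all} its edges in $R_\delta$, and keep the long ones. By Lemma~\ref{lem:thin}(iii) the total time is, up to polylogarithmic factors,
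\[
\sum_{v\in S}\sqrt{d(v)(\delta d(v)+1)}\le\Bigl(\delta n\sum_{v\in S}d(v)^2\Bigr)^{1/2}+\Bigl(n\sum_{v\in S}d(v)\Bigr)^{1/2}\le4\sqrt{n\Lambda}+\sqrt{2mn}\enspace .
\]
The first inequality uses Cauchy--Schwarz and the second uses Lemma~\ref{lem:long}(c).
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be an undirected graph with $n$ vertices, $m\ge n$ edges and integral weights at most $W\le n^{O(1)}$, and let $\lambda=\lambda_{st}(G)$. A quantum algorithm can with high probability output $\lambda$, the shore of a minimum $\st$ cut, and a maximum $\st$ flow, using $\tO(\sqrt{mn}+n\sqrt\lambda)$ adjacency list queries and time $\tO(n^{3/2}+n\sqrt\lambda)$. Both bounds are $\tO(n^{3/2}\sqrt W)$.
\end{theorem}

\begin{proof}
We implement Algorithm~\ref{alg:main}. By Theorem~\ref{thm:correct} every line is executed $\tO(1)$ times, so it suffices to bound the cost of one execution.

\paragraph{Line~\ref{line:thin}}
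By Lemma~\ref{lem:thin} this takes $\tO(\sqrt{mn})$ queries and time. The guarantees of that lemma hold for all cuts and vertices at once, so it does not matter that later potentials depend on its random choices.

\paragraph{Line~\ref{line:learn}}
By \eqref{eq:gamma}, the potential $y$ of a round satisfies $\Psi_{A,\delta}(y)<B\gamma\le\frac32B\lambda$. The first and third terms of \eqref{eq:Psi} then give
\[
\|y\|_H\le3B\lambda\qquad\text{and}\qquad\delta\|y\|_U\le2\delta\|y\|_{\tU}\le12B\lambda\enspace .
\]
Hence $\delta\|y\|_G\le15B\lambda$ and $\|y\|_{R_\delta}\le\frac32\delta\|y\|_U\le18B\lambda$. Claim~\ref{clm:find} applies with $\Lambda=18B\lambda=\tO(n\lambda)$, and we obtain $A'$ with $\tO(\sqrt{mn}+n\sqrt\lambda)$ queries and time. The claim also shows that $A$ and $H$ never have more than $\tO(n+n\sqrt\lambda)$ edges.

\paragraph{Line~\ref{line:min}}
For $b\ge0$ we have $(|z|-b)_+=(z-b)_++(-z-b)_+$. Up to an additive constant, $\Psi_{A,\delta}$ therefore has the form in Corollary~\ref{cor:dual}, with two arcs for each edge of $H+A$ and $O(J)$ arcs for each edge of $\tU$. Subdividing the latter avoids parallel arcs and adds only $\tO(n)$ vertices. Multiplying the objective by $4J2^L$ and measuring potentials in units of $\beta$ turns all data into polynomially bounded integers. This line thus takes time $\tO(n^{3/2}+n\sqrt\lambda)$ and no queries.

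\paragraph{Lines~\ref{line:gap}, \ref{line:return} and \ref{line:add}}
These lines only involve known edges. By Theorem~\ref{thm:mcf} they take time $\tO(n^{3/2}+n\sqrt\lambda)$.

\paragraph{Correctness and total cost}
There are $\tO(1)$ calls to Lemma~\ref{lem:thin} and to the flow algorithms, and $\tO(n)$ searches. With high probability they all succeed. The output is then correct by Theorem~\ref{thm:correct}, and the costs add up to the stated bounds.

It remains to remove the random string. A separate preliminary run of Lines~\ref{line:thin} and \ref{line:gap}, with $H$ empty, has a cost independent of $\lambda$ and determines $\lambda$ to within a constant factor by \eqref{eq:gamma}. We can therefore fix query and time budgets of the stated order before the main run starts, and abort if they are exceeded. Lemma~\ref{lem:random} then applies to both runs.
\end{proof}

\begin{corollary}\label{cor:matrix}
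With adjacency matrix access, the outputs in Theorem~\ref{thm:main} can be computed with high probability using $\tO(n^{3/2}+n\sqrt\lambda)$ queries and time.
\end{corollary}

\begin{proof}
Only Lines~\ref{line:thin} and \ref{line:learn} access the input. For these we use the matrix bounds of Lemma~\ref{lem:thin} and Claim~\ref{clm:find}.
\end{proof}

\section{Directed graphs}\label{sec:directed}
In this section graphs are directed, and $K(X)$ is the total weight of the arcs of $K$ that leave $X$. Potentials now have height $B=48n$, and they form a cube $\Ycal$ of dimension $n-2$. Parts (a) and (b) of Lemma~\ref{lem:long} do not refer to the graph, so they remain available. In place of $\|y\|_K$ we use the convex function
\[
F_K(y)=\sum_{(u,v)}w_K(u,v)\,(y_v-y_u)_+=\int_0^BK(X_\theta)\,d\theta\enspace .
\]

Given a parameter $\gamma\ge1$, put
\[
T=\frac{B\gamma}{8n\ln(8n^2W)},\qquad k_r=\frac{B\gamma}{4r\log_2(12\gamma)},\qquad\Phi(H)=-T\ln\E_{y\in\Ycal}\bigl[\exp(-F_H(y)/T)\bigr]\enspace ,
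\]
where the expectation is over the uniform distribution. As $T\le6\gamma$, there are at most $\log_2(12\gamma)$ powers of two in $[1,T]$. Let $\mu_H$ be the distribution on $\Ycal$ with density proportional to $\exp(-F_H/T)$, and let $\bar y$ be its mean. The \emph{score} of an arc $a=(u,v)$ of $G-H$ is $\sigma_a=w_G(a)(\bar y_v-\bar y_u)_+$.

Algorithm~\ref{alg:directed} either increases the flow value of $H$ by $\gamma/4$ or shows that it is within $\gamma$ of optimal. Arcs of small score are sought in the sets $Q_r$. For arcs of large score we make sure that no negative answer is paid for twice, as in \cite{LL16,BBEMN22}.

\begin{algorithm}[H]
\caption{Enlarging a known subgraph of a directed graph}
\label{alg:directed}
\hspace*{\algorithmicindent}\textbf{Input:} Adjacency matrix access to $G$, a known subgraph $H$, and $\gamma\ge1$.\\
\hspace*{\algorithmicindent}\textbf{Output:} An updated $H$, and one of the messages ``improved'' and ``close''.
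\begin{algorithmic}[1]
\State Set $\lambda_0\gets\lambda_{st}(H)$. Declare all triples $(u,v,\omega)$ with $\omega\in\{1,2,4,\dots\}$, $\omega\le W$, to be open.
\While{$\lambda_{st}(H)<\lambda_0+\gamma/4$}
  \State Compute the mean $\bar y$ of $\mu_H$ and the sets $Q_r$ for $\bar y$.
  \For{$r=1,2,4,\dots$ with $r\le T$ and $k_r\le|Q_r|$, until an arc is found}
    \State Search $Q_r$ for an arc with score in $(r/2,r]$, by Theorem~\ref{thm:search}(b) with $k=k_r$.\label{line:small}
  \EndFor
  \If{no arc has been found}
    \State List the open triples such that $(u,v)$ is not in $H$ and $\omega(\bar y_v-\bar y_u)>T/4$.
    \State Find the first listed triple with $w_G(u,v)\ge\omega$, by Theorem~\ref{thm:search}(c).\label{line:large}
    \State If there is none, return ``close''.
    \State Take the arc $(u,v)$ of this triple. The triples listed before it cease to be open.
  \EndIf
  \State Add the arc that was found to $H$.
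\EndWhile
\State Return ``improved''.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:directed}
Let $G$ be a directed graph with $n$ vertices and integral weights at most $W\le n^{O(1)}$, and let $\lambda=\lambda_{st}(G)$. There is a quantum algorithm that with high probability outputs a maximum $\st$ flow and the shore of a minimum $\st$ cut after $\tO(n^{3/2}+n\sqrt\lambda)$ adjacency matrix queries. This bound is $\tO(n^{3/2}\sqrt W)$.
\end{theorem}

Again we begin with two claims. The first uses Gr\"unbaum's inequality in the form of \cite[Lemma 5.12]{LV07}: under a log-concave density, every closed halfspace containing the mean has probability at least $1/e$.

\begin{claim}\label{clm:free}
We have $B\lambda_{st}(H)\le F_H(\bar y)\le\Phi(H)\le B\lambda_{st}(H)+B\gamma/4$. Adding an arc $a$ of $G-H$ to $H$ increases $\Phi(H)$ by at least $\min\{T,\sigma_a\}/5$.
\end{claim}

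\begin{proof}
The first inequality holds for every potential. The difference $\Phi(H)-\E_{\mu_H}[F_H]$ is $T$ times the relative entropy of $\mu_H$ with respect to the uniform distribution, so it is nonnegative. The second inequality now follows from Jensen's inequality.

For the third, let $y^*$ be $0$ on a minimum shore of $H$ and $B$ elsewhere, and let $\tau=1/(8n^2W)$. Since $F_H\le Bn^2W$ on $\Ycal$, convexity gives $F_H\le B\lambda_{st}(H)+B/8$ on the set $(1-\tau)y^*+\tau\Ycal$. This set takes up at least a $\tau^n$ fraction of $\Ycal$. Therefore
\[
\Phi(H)\le B\lambda_{st}(H)+B/8+Tn\ln(1/\tau)\le B\lambda_{st}(H)+B\gamma/4\enspace .
\]

Adding $a=(u,v)$ increases $\Phi(H)$ by $-T\ln\E_{\mu_H}[\exp(-w_G(a)(y_v-y_u)_+/T)]$. The density of $\mu_H$ is log-concave, so $y_v-y_u\ge\bar y_v-\bar y_u$ with probability at least $1/e$. The expectation is thus at most $1-(1-e^{-\sigma_a/T})/e$. Hence the increase is at least $T(1-e^{-\sigma_a/T})/e\ge\min\{T,\sigma_a\}/5$.
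\end{proof}

\begin{claim}\label{clm:augment}
Let $1\le\gamma\le n^{O(1)}$. If all its searches succeed, Algorithm~\ref{alg:directed} makes $\tO(n^{3/2}+n\sqrt\gamma)$ queries, and it returns ``close'' only if $\lambda<\lambda_0+\gamma$.
\end{claim}

\begin{proof}
At the start of each iteration of the while loop, Claim~\ref{clm:free} gives
\begin{equation}\label{eq:window}
B\lambda_0\le F_H(\bar y)\le\Phi(H)\le B\lambda_0+B\gamma/2\enspace .
\end{equation}

Suppose that an iteration returns ``close'' although $\lambda\ge\lambda_0+\gamma$. Define $X_\theta$ and $Z$ with respect to $\bar y$, and let $g(\theta)=H(X_\theta)-\lambda_0\ge0$ for $\theta\in[0,B)$. By \eqref{eq:window} the integral of $g$ is at most $B\gamma/2$. The arcs of $G-H$ leaving $X_\theta$ have total weight at least $\gamma-g(\theta)$, and for $\theta\notin Z$ they are all long. Integrating over $[0,B)\setminus Z$ shows that the long arcs of $G-H$ have total score at least
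\[
(B-12n)\gamma-B\gamma/2=B\gamma/4\enspace .
\]

On the other hand, no arc $a=(u,v)$ of $G-H$ has score above $T/2$. If one did, let $\omega$ be the largest power of two that is at most $w_G(a)$. The triple $(u,v,\omega)$ would be open and listed, so Line~\ref{line:large} would have found an arc. A long arc of positive score has score greater than $4$. Its score therefore lies in $(r/2,r]$ for a power of two $r\in[1,T]$. Its length is at most its score, so it lies in $Q_r$. For each $r$ there are fewer than $k_r$ such arcs, since either $|Q_r|<k_r$ or Line~\ref{line:small} found nothing. The total score of the long arcs is thus less than $B\gamma/4$, by the choice of $k_r$. This is a contradiction.

We now count queries. By Claim~\ref{clm:free} and \eqref{eq:window}, the added arcs satisfy
\begin{equation}\label{eq:budget}
\sum_a\min\{T,\sigma_a\}\le5B\gamma/2+T=O(n\gamma)\enspace ,
\end{equation}
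where each score is taken at the time the arc is added, and the term $T$ accounts for the last arc. By Lemma~\ref{lem:long}(a), the search in Line~\ref{line:small} costs $\tO(\sqrt{2nr/k_r})=\tO(r/\sqrt\gamma)$ queries. These costs grow geometrically with $r$. An iteration that succeeds at scale $r$ adds an arc of score greater than $r/2$. One that reaches Line~\ref{line:large} adds an arc of score greater than $T/4$ or ends the algorithm. So an iteration that adds the arc $a$ spends $\tO(\min\{T,\sigma_a\}/\sqrt\gamma)$ queries on Line~\ref{line:small}, and one that adds no arc spends $\tO(T/\sqrt\gamma)$. By \eqref{eq:budget} the total is $\tO(n\sqrt\gamma)$.

Equation \eqref{eq:budget} also shows that Line~\ref{line:large} is executed $O(n\gamma/T)=\tO(n)$ times. Let $j_i$ be the position of the triple found in the $i$th execution, or the length of the list if none is found. Each triple is passed over at most once, so $\sum_ij_i=\tO(n^2)$. By Cauchy--Schwarz the total cost of this line is $\sum_i\tO(\sqrt{j_i})=\tO(n^{3/2})$.
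\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
Start with $H$ empty, and run Algorithm~\ref{alg:directed} with $\gamma=1,2,4,\dots$ until it first returns ``close'', say at $\gamma^*$. If $\gamma^*>1$, then the previous call increased $\lambda_{st}(H)$ by at least $\gamma^*/8$. Hence $\gamma^*\le\max\{1,8\lambda\}$.

Next, for each $\gamma=\gamma^*/2,\gamma^*/4,\dots,1$, repeat the algorithm until it returns ``close''. When we reach a value $\gamma$ we have $\lambda-\lambda_{st}(H)<2\gamma$, so at most $8$ of these calls return ``improved''. At the end $\lambda-\lambda_{st}(H)<1$. By integrality, a maximum flow of $H$ is then a maximum flow of $G$. By Claim~\ref{clm:augment} the calls make $\tO(n^{3/2}+n\sqrt\lambda)$ queries in total.

The vertices reachable from $s$ in the residual graph of this flow in $G$ form a minimum shore. To find them, we process each reached vertex $u$ once. Using Theorem~\ref{thm:search}(a), we find the $j_u$ unreached vertices to which $u$ has positive residual capacity. As $\sum_uj_u\le n$, this takes $\sum_u\tO(\sqrt{n(j_u+1)})=\tO(n^{3/2})$ queries. The whole algorithm makes polynomially many searches, so with high probability they all succeed.
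\end{proof}

\section{Quantum lower bounds}
We prove one lower bound for computing $\lambda$ and one for finding a flow. Both use the adversary method.

\begin{lemma}[\cite{Amb02}]\label{lem:adversary}
Let $\phi$ be a partial Boolean function, and let $R\subseteq X\times Y$ for nonempty sets $X\subseteq\phi^{-1}(0)$ and $Y\subseteq\phi^{-1}(1)$. Suppose that every input in $X$ is related to at least $p$ inputs and every input in $Y$ to at least $p'$. Let $\ell_{x,i}$ be the number of inputs related to $x$ that differ from it in position $i$. If $\ell_{x,i}\ell_{y,i}\le\ell$ whenever $(x,y)\in R$ and $x_i\ne y_i$, then computing $\phi$ with bounded error takes $\Omega(\sqrt{pp'/\ell})$ quantum queries.
\end{lemma}

The hard instances are built from degree-preserving edge swaps, as are those in \cite{AAL21,LRL26}. For $z\in\{0,1\}^{k\times k}$, the \emph{switch} of $z$ has left vertices $a_i,a'_i$ and right vertices $b_i,b'_i$, for $1\le i\le k$. If $z_{ij}=0$ it contains the edges $\{a_i,a'_j\}$ and $\{b_i,b'_j\}$. If $z_{ij}=1$ it instead contains the \emph{crossing} edges $\{a_i,b'_j\}$ and $\{b_i,a'_j\}$. In either case these edges occupy position $j$ in the lists of $a_i,b_i$ and position $i$ in the lists of $a'_j,b'_j$.

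A \emph{chain} consists of $q$ switches and further sets $C_0,\dots,C_q$ of $k$ vertices each. Every left vertex of the $p$th switch is joined to all of $C_{p-1}$, and every right vertex to all of $C_p$. All edges have weight $1$. The degrees are fixed, and each entry of the lists or the matrix depends on at most one bit of the switches. A query to the chain can thus be simulated with $O(1)$ queries to these bits.

\begin{claim}\label{clm:chain}
Suppose that the matrix of every switch in a chain has exactly $h$ ones. Join $s$ to each vertex of $C_0$, and $t$ to each vertex of $C_q$, by disjoint connections of capacity at least $2h/k$. Then $\lambda=2h$, and every maximum flow saturates every crossing edge.
\end{claim}

\begin{proof}
The $2h$ crossing edges of any one switch form an $\st$ cut, so it suffices to exhibit a flow of value $2h$. Send one unit from left to right on each crossing edge. A switch vertex with $c\le k$ crossing edges balances this by using $c/k$ units on each of its $k$ edges to the adjacent set $C_p$. Then exactly $2h/k$ units pass through every vertex of every $C_p$.
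\end{proof}

The case $W=1$, $F=n$ of the next theorem, for adjacency lists, is due to \cite{LRL26}.

\begin{theorem}\label{thm:lower_value}
Let $1\le W\le n$ and $2\le F\le nW$. Computing $\lambda_{st}(G)$ with bounded error on undirected $n$-vertex graphs with integral weights at most $W$ and $\lambda_{st}(G)\le F$ takes $\Omega(n\sqrt F)$ quantum queries, in either model. In particular, without the promise on $\lambda_{st}(G)$ it takes $\Omega(n^{3/2}\sqrt W)$ queries.
\end{theorem}

\begin{proof}
We may assume that $n$ is large. Let $k=\lfloor(n-2)/6\rfloor$ and $h=\lfloor\min\{F,kW,k^2\}/2\rfloor$, so that $h\ge1$ and $h=\Theta(F)$. Take a chain with one switch, whose matrix $z$ has $h-1$ or $h$ ones. Join $s$ to $C_0$ and $t$ to $C_1$ by edges of weight $W$, and pad with isolated vertices. By Claim~\ref{clm:chain} we have $\lambda=2|z|\le F$, so $\lambda$ determines $|z|$. Relate two matrices if they differ in one entry. Lemma~\ref{lem:adversary} applies with $p=k^2-h+1$, $p'=h$ and $\ell=1$, and gives $\Omega(k\sqrt h)=\Omega(n\sqrt F)$.
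\end{proof}

An undirected graph can be viewed as a symmetric directed graph, so this bound also applies in the setting of Theorem~\ref{thm:directed}. For our last bound we use that a flow is output as a list of the edges it uses, together with the amounts they carry.

\begin{theorem}\label{thm:lower_flow}
Let $n\le m\le n^2$. Finding a maximum $\st$ flow with bounded error in simple graphs with $O(n)$ vertices and $O(m)$ edges takes $\Omega(\min\{m,n^{3/2}\})$ quantum adjacency list queries.
\end{theorem}

\begin{proof}
Let $k=\max\{2,\lfloor m/n\rfloor\}$, $q=\lceil n/k\rceil$ and $h=\min\{n,\lfloor k^2/2\rfloor\}$. Take a chain of $q$ switches. Join $s$ to each vertex of $C_0$, and $t$ to each vertex of $C_q$, by $\lceil2h/k\rceil$ new paths of length two. The graph is simple, with $O(n)$ vertices and $O(qk^2+n)=O(m)$ edges.

In the matrix of each switch, fix $h$ disjoint blocks of $2b$ entries, where $b=\lfloor k^2/(2h)\rfloor\ge1$. We promise that each block contains exactly one $1$ and that all other entries are $0$. By Claim~\ref{clm:chain}, a maximum flow reveals every crossing edge, and hence all the matrices. In particular it reveals the parity of the number of blocks whose $1$ lies in the first half of the block.

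Relate two inputs if one is obtained from the other by moving a single $1$ to the other half of its block. Related inputs have different parities, and each input is related to $qhb$ others. We have $\ell_{x,i}=b$ if $x_i=1$ and $\ell_{x,i}\le1$ if $x_i=0$, so we may take $\ell=b$. Lemma~\ref{lem:adversary} gives the lower bound
\[
\Omega(qh\sqrt b)=\Omega(qk\sqrt h)=\Omega(\min\{m,n^{3/2}\})\enspace .\qedhere
\]
\end{proof}

\end{document}
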